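\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\title{Monochromatic exponents of unstable spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\one}{\mathbf{1}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\begin{abstract}
The $v_n$-periodic homotopy groups of an unstable sphere are annihilated by a fixed power of $p$. We show that the analogous statement for $v_{n-1}$ is false at every prime, for every $n\geq3$ and every sphere of dimension at least two, both telescopically and $K(n)$-locally. In contrast, the $K(2)$-local groups of every sphere are annihilated by a fixed power of $v_1$. We also prove that, at all heights, the Morava $E$-homology of the Bousfield-Kuhn functor of an odd sphere lies in a single parity.
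\end{abstract}

\maketitle

\section{Introduction}

We will study bounded torsion in the unstable homotopy of spheres. At chromatic height zero the answer is classical. James and Toda proved that the $p$-torsion of $\pi_*S^q$ is bounded, and Cohen, Moore and Neisendorfer \cite{cmn} found the optimal bound $p^m$ for $S^{2m+1}$ at odd primes. One would like to know whether $p=v_0$ can be replaced by $v_h$. For $v_1$ this question is on Hovey's problem list \cite{hov}.

The question can be asked in each periodic layer $\Phi_nS^q$, where $\Phi_n$ is the Bousfield-Kuhn functor and $n>h$. For odd $q$, this spectrum has a finite Goodwillie tower \cite{am}. Wang \cite{wang14} computed the first attaching map of the tower on Morava $E$-theory. He went on to compute $\pi_*L_{K(2)}\Phi_2S^3$ for $p\geq5$, and found that $v_1^2$ annihilates these groups \cite{wang15}. He suggested that this is an instance of a general bound on unstable $v_h$-torsion, and the problem appears under (B) in the list of open problems in \cite{heuts}. It cannot be decided by homology alone: in Wang's example $v_1$ acts injectively on the $E$-homology.

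In this paper we will show that the general bound does not exist. It fails for every $h\geq2$, at every prime and on every sphere of dimension at least two. What survives is Wang's case $h=1$, $n=2$, which we will prove for all spheres and all primes. Both results need the $E$-homology of $\Phi_nS^{2m+1}$. Behrens and Rezk \cite{br} constructed a spectral sequence for it, which was evaluated at heights at most two in \cite{rez13}, \cite{wang15} and \cite{zhu}. We will show that it is concentrated on one line at every height.

\subsection{Backgrounds and notations}

\subsubsection{Morava $E$-theory and the Bousfield-Kuhn functor}\label{bk}

Fix a prime $p$. Let $E$ be the Morava $E$-theory of the Honda formal group of height $n$. Thus $E_0=W(\mathbb{F}_{p^n})[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\mm$, and $E_{2t}=\omega^t$. Put $I_h=(p,u_1,\dots,u_{h-1})$. We write $E^\wedge_*$ for completed homology, and $\bar E$ for the extension of $E$ with residue field $\bar{\mathbb{F}}_p$. The stabilizer group is $S_n=\mathcal{O}_D^\times$, the extended stabilizer group is $G_n$, and $U_k=1+p^k\mathcal{O}_D$.

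The functor $\Phi_n$ takes values in $T(n)$-local spectra, and $\Phi_{K(n)}=L_{K(n)}\Phi_n$; see \cite{kuhn08}. We write $B$ for the topological abelian group $B\ZZ/p$.

For odd $q$, the spectrum $\Phi_nS^q$ has a finite filtration whose layers are summands of localized Thom spectra of representations of $(\ZZ/p)^k$; see \cite{am}, \cite{ad} and \cite[Section 7]{kuhn07}. Even spheres are reduced to odd ones by the fibration
\begin{equation}\label{ehp}
S^{2m-1}\rightarrow\Omega S^{2m}\rightarrow\Omega S^{4m-1}.
\end{equation}
A representation sphere is a finite equivariant complex. Hence $\Phi_nS^q$ always lies in the thick subcategory generated by the spectra $L_{T(n)}\Sigma^\infty B^k_+$, $k\geq0$.

\subsubsection{Exponents}

Let $1\leq h<n$. Let $V$ be a finite spectrum of type $h$ with a $v_h$-self map $v$.

\begin{defi}
A $T(n)$-local spectrum $Y$ has a $v_h$-exponent if some power of $v$ annihilates $\pi_*(Y\wedge V)$ in all degrees at once.
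\end{defi}

Spectra with a $v_h$-exponent form a thick subcategory. The notion is independent of $V$ and $v$, by the thick subcategory theorem and the asymptotic uniqueness and naturality of self maps \cite{hs}.

\begin{lem}\label{crit}
$Y$ has a $v_h$-exponent if and only if there is a $c$ such that $1\wedge v^c\wedge1$ annihilates $\pi_*(Y\wedge V\wedge V/v^a)$ for all $a$.
\end{lem}
\begin{proof}
The condition is necessary because the number of cells of $V/v^a$ does not depend on $a$. Conversely, let $N=\pi_*(Y\wedge V\wedge V)$, and choose $b\geq c$ such that $v^b\wedge1=1\wedge v^b$. The case $a=2b$ gives $v^bN=v^{2b}N$. So every element of $v^bN$ lifts to the inverse limit of $N$ along $v$. This limit is zero, because there are no nonzero maps from a $v_h$-telescope to a $T(n)$-local spectrum.
\end{proof}

\subsubsection{Results we will quote}

Smash products of local spectra are localized implicitly. We will use the following facts.

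\begin{enumerate}
\item[(F1)] A dualizable $T(n)$-local spectrum with trivial $K(n)$-homology is zero. Each nonzero compact object of $\Sp_{T(n)}$ generates all compact objects as a thick subcategory. These follow from \cite{hs}.

\item[(F2)] In $\Sp_{T(n)}$, and in any presentably symmetric monoidal $\Sp_{T(n)}$-linear $\infty$-category, the norm identifies colimits and limits over $\pi$-finite spaces \cite{csy1}. So such limits commute with tensor products and preserve dualizable objects. In particular $\Phi_nS^q$ is dualizable.

\item[(F3)] The cyclotomic extension $A_n$ of the $T(n)$-local sphere is a faithful $\Fp^\times$-Galois extension, and it maps to $\bar E$. As a spectrum it is $\bigoplus_{j=0}^{p-2}P^{\wedge j}$, where $P^{\wedge(p-1)}$ is the unit \cite{csy2}. For $0\leq j\leq n$, the Fourier transform is an equivalence of Hopf algebras $A_n[K(\ZZ/p,j)]\simeq A_n^{K(\ZZ/p,n-j)}$ \cite[Theorem A]{bcsy}.

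\item[(F4)] Let $h\geq2$. If $N$ is a $T(h)$-local spectrum with an action of the topological group $B$, and $N^{hB}=0$, then $N=0$. This follows from the affineness of $K(\ZZ/p,2)$ \cite[Theorem B]{bcsy}. It is false for $h=1$.

\item[(F5)] Let $p$ be odd. Suspension extends to a homomorphism $\alpha\mapsto S^\alpha$ from $\lim_k\ZZ/p^k|v_n|$ to the Picard group of $\Sp_{T(n)}$. The module $K(n)_*S^\alpha$ is generated in degree $\alpha$ modulo $|v_n|$. For every compact $F$, the spectrum $S^\alpha\wedge F$ is an integer suspension of $F$. This is \cite[Theorem A]{keidar}, together with its construction by suspensions on an exhaustion of the category of compact objects.

\item[(F6)] Let $Z\neq0$ be a finite dimensional $\ZZ/2$-graded vector space in characteristic $p$. There is an idempotent $s\in\ZZ_{(p)}[\Sigma_k]$, for some $k$, such that $sZ^{\otimes k}\neq0$, while $sZ_1^{\otimes k}=0$ for every graded subspace $Z_1\subset Z$ with smaller even part. This is due to Smith; see \cite[Appendix C]{rav92}. We call $X\mapsto sX^{\otimes k}$ the Smith functor of $Z$.
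\end{enumerate}

\subsection{Statement of the main results}

\begin{thm}\label{main}
Let $p$ be any prime, $n\geq3$ and $q\geq2$. Then neither $\Phi_nS^q$ nor $\Phi_{K(n)}S^q$ has a $v_{n-1}$-exponent.
\end{thm}

At large primes we can treat all the intermediate heights as well.

\begin{thm}\label{large}
Let $2\leq h<n$, $q\geq2$ and $2(p-1)>n^2+n$. Then $\Phi_{K(n)}S^q$ has no $v_h$-exponent.
\end{thm}

The hypotheses $n\geq3$ and $h\geq2$ cannot be dropped.

\begin{thm}\label{vone}
For every prime $p$ and every $q\geq2$, the spectrum $\Phi_{K(2)}S^q$ has a $v_1$-exponent.
\end{thm}

The homological input is the following theorem.

\begin{thm}\label{ehom}
For all $p$, $n\geq1$ and $m\geq0$, the groups $E^\wedge_i\Phi_nS^{2m+1}$ vanish unless $i\equiv n+1$ modulo $2$. Let $M_m$ be the group in degree $1-n$, and let $\mathcal{O}$ be the localization of $E_0$ at the prime ideal $(p)$. Then
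$$M_m\otimes_{E_0}\mathcal{O}\cong(\mathcal{O}/p^m)^{\oplus\rho},\qquad \rho=(p-1)(p^2-1)\cdots(p^{n-1}-1).$$
\end{thm}

\begin{rem}
In particular $p^{m-1}$ is nonzero on the spectrum $\Phi_nS^{2m+1}$, for all $m,n\geq1$. In this sense the bound of Cohen, Moore and Neisendorfer is attained at every height.
\end{rem}

\subsection{Outline of the proof}

The spectral sequence of \cite{br} starts from a complex built out of the finite subgroups of the Lubin-Tate group. At a point where the connected part has height $h$, this complex is a tensor product of a connected factor and an \'etale factor. The \'etale factor has no cohomology below degree $n-h$. Such points have codimension at least $h$, and a depth argument gives Theorem \ref{ehom}.

For Theorem \ref{main}, let $h=n-1$ and suppose that $Y=\Phi_nS^q$ has a $v_h$-exponent. We first extend the periodicity theorem to the invertible spectrum $P$ of (F3). This shows that $A_n\wedge Y$ has an exponent too, so that it is $T(h)$-acyclic. Next we localize the $T(n)$-local cochains of $B$ at $T(h)$. After passing to a direct factor of the base, the result is a union of $p$ torsors under $B$. By (F4), acyclicity over that factor passes from a module $M$ to $M^B$. But $Y$ is itself built from powers of $B$, so acyclicity passes from $Y$ to its endomorphism ring. This contradicts Theorem \ref{ehom}.

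Theorem \ref{large} is an algebraic version of this. An exponent would bound the $v_h$-order of a class fixed by $U_k$ by a multiple of $p^k$, whereas orders of size $p^{hk}$ occur. For $h=1$ there is no conflict. In that case the torsors split into nontrivial weights, and we prove Theorem \ref{vone} by showing that these weights have almost no cohomology.

\subsection{Organization of the paper}

Section \ref{se} proves Theorem \ref{ehom}. Section \ref{sp} treats the periodicity of $P$, and Section \ref{sb} the cochains of $B$. These are combined in Section \ref{sm} to prove Theorem \ref{main}. Theorems \ref{large} and \ref{vone} are proved in Sections \ref{sl} and \ref{sv}. In Section \ref{sa} we will say what follows for actual homotopy groups, and what remains open.

\section{The Morava $E$-theory of odd spheres}\label{se}

Let $\GG$ be the $p$-divisible group of $E$, and let $\Lambda$ be an $E_0$-algebra. Let $\Sub$ be the scheme of finite flat subgroups of $\GG_\Lambda$, ordered by inclusion. For an open and closed subscheme $U\subset\Sub$, let $\Ch(U)$ be the cochain complex of this ordered scheme with coefficients in the functor $H\mapsto\Lie(\GG/H)^{\otimes m}$. So an $s$-cochain is a section of $\Lie(\GG/H_s)^{\otimes m}$ over the scheme of chains $H_0\subset\dots\subset H_s$ in $U$. Put
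$$C(\GG_\Lambda)=\ker\big(\Ch(\Sub)\rightarrow\Ch(\Sub\setminus\{0\})\big).$$

By Strickland's theorem \cite{str}, the normalization of $C(\GG)$ is the cobar complex for $\mathrm{Ext}_\Gamma(\omega^m,\mathrm{nul})$. Here $\Gamma$ is the ring of additive power operations, and $\mathrm{nul}$ is $E_0$ with zero operations. The spectral sequence of \cite[Sections 9 and 10]{br}, in the form of \cite[2.13]{rez13} and \cite{zhu}, reads
\begin{equation}\label{brss}
H^s(C(\GG))\otimes\omega^t\Rightarrow E^\wedge_{2t+1-s}\Phi_nS^{2m+1}.
\end{equation}
It is induced by the Goodwillie tower, and it is natural for automorphisms of $E$.

Filter the normalized complex by the order $p^k$ of $H_s$. Rezk's Koszul theorem (\cite{rez12}, recalled in \cite[Section 2]{br}) says that the $k^{th}$ graded piece has finite free cohomology, concentrated in degree $k$, and is acyclic for $k>n$. So $C(\GG)$ is equivalent to a complex of finite free modules
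$$C=(C^0\rightarrow\dots\rightarrow C^n),$$
and $C\otimes\Lambda$ computes the cohomology of $C(\GG_\Lambda)$ for every $\Lambda$.

We begin with a combinatorial lemma. Its proof is the deletion and contraction argument familiar from matroid theory. Let $T$ be an $\Fp$-vector space of dimension $r$ with a finite spanning family $(w_i)_{i\in I}$. For a covariant functor $F$ from subspaces of $T$ to modules, form the \v{C}ech complex
$$\check C(F)=\bigoplus_{S\subset I}F(\langle w_i:i\in S\rangle),$$
with the summand $S$ in degree $|S|$. When no family is named, we take one vector from each line.

\begin{lem}\label{cech}
Suppose $F$ is a functor on all finite dimensional $\Fp$-vector spaces and linear maps. Then $H^j\check C(F)=0$ for $j<r$, for any spanning family.
\end{lem}
\begin{proof}
We use induction on $|I|$. Suppose first that the family is a basis. The coordinate projections give commuting idempotents on $F(T)$. They split the complex into cubes indexed by subsets $S_0\subset I$, each constant on the sets $S\supset S_0$ and zero elsewhere. Only $S_0=I$ contributes cohomology, and it does so in degree $r$.

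Otherwise some $w_i$ lies in the span of the others. The summands with $i\notin S$ form a quotient complex, to which the induction applies with the same $r$. Write $T=\langle w_i\rangle\oplus T'$. The summands with $i\in S$ form the complex of the functor $F(\langle w_i\rangle\oplus-)$, for the projection of the remaining family to $T'$, shifted up by one. Since $\dim T'\geq r-1$, this subcomplex also has no cohomology below degree $r$.
\end{proof}

Now let $\Lambda$ be an Artinian local $E_0$-algebra of residue characteristic $p$, and let
$$0\rightarrow\GG^0\rightarrow\GG_\Lambda\xrightarrow{\pi}\GG^{et}\rightarrow0$$
be the connected-\'etale sequence. Assume that all geometric subgroups of $T=\GG^{et}[p]$ are defined over $\Lambda$. For $W\subset T$, let $X_W$ be the scheme of homomorphisms $W\rightarrow\GG_\Lambda$ lifting the inclusion. It is a torsor under $\Hom(W,\GG^0[p])$.

\begin{lem}\label{prod}
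There is a natural equivalence
$$C(\GG_\Lambda)\simeq\check C\big(W\mapsto\mathcal{O}(X_W)\big)\otimes_\Lambda C(\GG^0).$$
\end{lem}
\begin{proof}
Let $\Sub_{\geq W}$ and $\Sub_W$ be the open and closed subschemes of $\Sub$ on which $\pi(H)\supset W$ and $\pi(H)=W$ respectively. A prime will denote the additional condition $H\cap\GG^0\neq0$. Put
$$D(W)=\ker\big(\Ch(\Sub_{\geq W})\rightarrow\Ch(\Sub'_{\geq W})\big),$$
and define $F(W)$ in the same way from $\Sub_W$.

The complex $D(W)$ consists of the cochains on those chains for which $H_0$ is \'etale and $\pi(H_0)\supset W$. Over a component of such chains, the \v{C}ech direction of $\check C(D)$ is the constant cube on the set of lines in $\pi(H_0)$. This is exact unless $H_0=0$. Therefore $C(\GG_\Lambda)\rightarrow\check C(D)$ is an equivalence.

For $H$ in $\Sub_{\geq W}$, the subgroup $r_W(H)=H\cap\pi^{-1}(W)$ is open and closed in $H$, and so it is finite flat. The map $r_W$ is an order preserving retraction onto $\Sub_W$. It satisfies $r_W(H)\subset H$, and it changes neither $H\cap\GG^0$ nor $\Lie(\GG/H)$. By the usual prism homotopy, $r_W^*:F(W)\rightarrow D(W)$ is an equivalence. For $W\subset W'$ we have $r_Wr_{W'}=r_W$, so these equivalences are natural in $W$.

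Finally, consider a chain in $\Sub_W$ with $H_0$ \'etale. It has $H_i=H_0\times(H_i\cap\GG^0)$. So it amounts to a point of $X_W$ together with a chain in $\GG^0$ starting at $0$. Hence $F(W)=\mathcal{O}(X_W)\otimes C(\GG^0)$, naturally in $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ehom}]
Let $\mathfrak{p}\subset E_0$ be a prime of codimension $d$, with residue field $\kappa$. We claim that
\begin{equation}\label{fib}
H^j(C\otimes\kappa)=0\quad\text{for }j<n-d.
\end{equation}
We may pass to the algebraic closure of $\kappa$. In characteristic zero, $\Sub$ and $\Sub\setminus\{0\}$ are ordinary directed posets and all the coefficient maps are invertible, so the complex is acyclic. In characteristic $p$, let $h$ be the height of $\GG^0$. Then $I_h\subset\mathfrak{p}$, so $h\leq d$. The connected-\'etale sequence splits, so $\mathcal{O}(X_W)=\mathcal{O}(\Hom(W,\GG^0[p]))$ is functorial for all linear maps. Lemmas \ref{cech} and \ref{prod} give vanishing for $j<n-h$. This proves (\ref{fib}).

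Now we argue as in the acyclicity lemma of Peskine and Szpiro. If $C$ is not acyclic, let $i$ be minimal with $H^i(C)\neq0$. Let $\mathfrak{p}$ be an associated prime of $H^i(C)$, of codimension $d$. Since $E_0$ is regular, $C\otimes\kappa\simeq R\Hom(\kappa,C_\mathfrak{p})[d]$. Thus
$$H^{i-d}(C\otimes\kappa)=\Hom(\kappa,H^i(C)_\mathfrak{p})\neq0,$$
and (\ref{fib}) gives $i\geq n$. So (\ref{brss}) is concentrated on the line $s=n$, and $C$ is a free resolution of $M_m=H^n(C)$.

For the last assertion, take $\Lambda=\mathcal{O}^{sh}/p^{m+1}$, where $\mathcal{O}^{sh}$ is the strict henselization. Now $\GG^0$ has height one, and its only subgroups are the $\GG^0[p^k]$. So $C(\GG^0)$ is equivalent to $p^m:\Lambda\rightarrow\Lambda$, in degrees $0$ and $1$. This settles the case $m=0$.

Let $m\geq1$. The \v{C}ech factor in Lemma \ref{prod} is a bounded complex of finite free modules. Over the residue field it has no cohomology below degree $n-1$, by Lemma \ref{cech}. It has none above that degree, because $C$ stops in degree $n$. So it is equivalent to a free module in degree $n-1$. The M\"obius function of the lattice of subspaces is $\mu(0,W)=(-1)^jp^{j(j-1)/2}$ for $\dim W=j$, so its Euler characteristic is
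$$\sum_{W\subset T}\mu(0,W)\,p^{\dim W}=\prod_{i=1}^{n-1}(1-p^i).$$
Hence $M_m\otimes\Lambda\cong(\Lambda/p^m)^{\oplus\rho}$. Since $\mathcal{O}$ is a discrete valuation ring, this determines $M_m\otimes\mathcal{O}$.
\end{proof}

\begin{cor}\label{supp}
For $q\geq2$, the support of $E^\wedge_*\Phi_nS^q$ contains every prime ideal that contains $p$.
\end{cor}
\begin{proof}
The support is closed, so it suffices to consider $(p)$. The odd case is part of the theorem. If the homology of $\Phi_nS^{2m}$ vanished at $(p)$, then (\ref{ehp}) would give $M_{m-1}\otimes\mathcal{O}\cong M_{2m-1}\otimes\mathcal{O}$. These modules have different exponents.
\end{proof}

\section{Periodicity of the cyclotomic twist}\label{sp}

In this section we will show that exponents survive the passage to the cyclotomic extension. For $p=2$ the extension is trivial, so we assume that $p$ is odd. We write $\Sph$ for the $T(n)$-local sphere.

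\begin{lem}\label{triv}
Suppose $L^{\wedge(p-1)}\simeq\Sph$, and $K(n)_*L$ is generated in degree zero. Then $L\wedge F\simeq F$ for every compact $F$.
\end{lem}

This is related to the theorem on lifting Galois extensions announced by Burklund, Clausen and Levy; see the introduction of \cite{keidar}. We will give a direct proof.

\begin{proof}
The dimension of $L$ squares to $1$, and $\pi_0\Sph$ has no nontrivial idempotents by (F1). So the dimension is $\pm1$, and $K(n)$-homology shows that it is $1$. By Kummer theory \cite[Proposition 3.23]{csy2}, the spectrum $D=\bigoplus_{j=0}^{p-2}L^{\wedge j}$ is then a cyclic Galois extension of $\Sph$. After rescaling the trivialization of $L^{\wedge(p-1)}$ by a unit, we have
$$K(n)_*D=K(n)_*[z]/(z^{p-1}-1),\qquad z\in K(n)_0L.$$
So the $K(n)$-homology of a $D$-module splits into parts indexed by the values $\zeta\in\Fp^\times$ of $z$. Each part is a symmetric monoidal functor, because $D$ is separable. We will construct a nonzero module whose homology lives at $\zeta=1$ only.

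Choose a finite spectrum $W_0$ with as few cells as possible, subject to having a map $f_0:W_0\rightarrow L$ which is nonzero on $K(n)$-homology. Let $g_0:W_0\rightarrow S^t$ be the projection to the last cell. By minimality, $f_0$ and $g_0$ have the same kernel on $K(n)$-homology. In particular $|v_n|$ divides $t$.

Choose also a type $n$ complex $F_0$, with a map $e:F_0\rightarrow\Sph$ which is nonzero on $K(n)$-homology, and with a self map inducing $v_n^{p^k}$. We have $L^{\wedge p^k}\simeq L$, and a power of the self map gives $\Sigma^{tp^k}F_0\simeq F_0$ locally. So $f_0^{\wedge p^k}$, $g_0^{\wedge p^k}$ and $e$ give maps
$$f:W\rightarrow L,\qquad g:W\rightarrow\Sph,\qquad W=W_0^{\wedge p^k}\wedge F_0.$$
After multiplying $f$ by an integer we have $f_*=zg_*\neq0$.

Let $X$ be the fiber of the $D$-linear extension $D\wedge W\rightarrow D$ of $f-g$. At $\zeta$ this map induces $(\zeta-1)g_*$. If $K(n)_*W$ has even and odd dimensions $(a,b)$, then $K(n)_*X$ has dimensions $(a,b+1)$ at $\zeta=1$, and $(a-1,b)$ at the other points. Apply the Smith functor of a space of dimension $(a,b+1)$ to $X$, in $D$-modules. We get a $D$-module $N$, compact as a spectrum, whose homology is nonzero at $\zeta=1$ and zero elsewhere.

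Call a $D$-module decomposable if it is compact as a spectrum and is a sum $\bigoplus X_\zeta$, with the homology of $X_\zeta$ living at $\zeta$. For $\zeta\neq\zeta'$, the spectrum $\Hom_D(X_\zeta,X'_{\zeta'})$ is dualizable and $K(n)$-acyclic, so it is zero by (F1). Hence the decomposable modules form a thick subcategory. It contains the free module $D\wedge N$, which is the sum of the Galois conjugates of $N$. By (F1) it contains $D\wedge F$ for every compact $F$.

Write $D\wedge F=\bigoplus F_\zeta$. The two maps $F\rightarrow D\wedge F\rightarrow F_1$ and $L\wedge F\rightarrow D\wedge F\rightarrow F_1$ are isomorphisms on $K(n)$-homology. So they are equivalences.
\end{proof}

\begin{cor}\label{twist}
If a $T(n)$-local spectrum $Y$ has a $v_{n-1}$-exponent, then so does $A_n\wedge Y$.
\end{cor}
\begin{proof}
The degree of $K(n)_*P$ is an element of $\ZZ/|v_n|$ killed by $p-1$. It lifts to an element $\alpha$ of $\lim_k\ZZ/p^k|v_n|$ which is also killed by $p-1$. Apply the lemma to $P\wedge S^{-\alpha}$. By (F5), it follows that $P\wedge F$ is a suspension of $F$ for every compact $F$.

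Take $F=L_{T(n)}V/v^a$, with $V$ of type $n-1$. Then $\pi_*(P^{\wedge j}\wedge Y\wedge V\wedge V/v^a)$ is a shift of $\pi_*(Y\wedge V\wedge V/v^a)$, compatibly with the self map of the factor $V$. Now use Lemma \ref{crit}.
\end{proof}

\section{The cochains of $B\ZZ/p$ one height below}\label{sb}

Let $h=n-1\geq2$. Over the height $h$ locus of Lubin-Tate space, $\GG[p]$ is a union of $p$ torsors under its connected part. This is the geometry behind transchromatic character theory \cite{sta}, and the same locus is studied by $p$-adic methods in \cite{coht}. We need a version over the telescopic sphere. There we cannot test equivalences in $E$-theory, since it is not clear that $E$ detects them after $T(h)$-localization. We will use a Smith functor to bound ranks instead.

Let $\mathcal{S}$ be either $\Sp_{T(n)}$ or $\Sp_{K(n)}$, with unit $\Sph$. Let $A\in\mathcal{S}$ be the localization of $A_n$, and let $\mathcal{C}$ be the category of dualizable $A$-modules in $\mathcal{S}$. Form the tensor product of presentable $\infty$-categories
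$$\mathcal{D}=\mathrm{Ind}(\mathcal{C})\otimes\mathrm{Mod}_{A_h}(\Sp_{T(h)}).$$
Let $\one$ be its unit. Let $\lambda:\mathcal{C}\rightarrow\mathcal{D}$ be the evident exact symmetric monoidal functor, and put $\Theta=\Hom(\one,-)$. The unit of $\mathrm{Ind}(\mathcal{C})$ is compact, so
$$\Theta\lambda M=L_{T(h)}(A_h\wedge M),$$
where $M$ is regarded as a spectrum on the right.

Put $H=\lambda(A^B)$. By (F2) we have $\lambda(A^{B\times B})=H\otimes H$, so $H$ is a Hopf algebra. The group $B$ acts on it by translation. For a commutative algebra $R$ in $\mathcal{D}$, the homotopy classes of algebra maps $H\rightarrow R$ form an $\Fp$-vector space. We call its elements points over $R$. There is a natural map of Hopf algebras
$$r:H\rightarrow\one^B,$$
where the limit on the right is formed in $\mathcal{D}$. It is $B$-equivariant.

\begin{lem}
There is an idempotent $e\in\pi_0\Theta H$ such that $r$ induces an equivalence $eH\simeq\one^B$.
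\end{lem}
\begin{proof}
The norm map of $B$, viewed as a cohomology class of $B\times B$, is the transfer of $1$ along the diagonal; compare \cite[Section 3]{wang14}. So by (F2) this transfer defines equivalences $c:H^\vee\rightarrow H$ and $c':(\one^B)^\vee\rightarrow\one^B$. By Frobenius reciprocity they are module maps, up to homotopy. The diagonal is a finite covering, and exact functors preserve transfers along finite coverings. Hence $c'=rcr^\vee$. It follows that $cr^\vee(c')^{-1}$ is an $H$-linear section of $r$. We take $e$ to be its value on $1$.
\end{proof}

A point $g$ over $R$ gives an idempotent $e(g)\in\pi_0\Theta R$. The points with $e(g)=1$ are those which factor through $r$, so they form a subgroup.

\begin{lem}\label{rank}
Suppose there are $p+1$ points $g_0,\dots,g_p$ over $R$, with $e(g_i-g_j)=0$ for all $i\neq j$. Then $R=0$.
\end{lem}
\begin{proof}
Let $x$ be the tautological point over $R\otimes H$. The idempotents $e(x-g_i)$ are orthogonal, by the subgroup property. By translation, each of them cuts out a copy of $R\otimes\one^B$. So the $R$-module $R\otimes H$ has $R\otimes Z$ as a retract, where $Z$ is the sum of $p+1$ copies of the cochains of $B$ with values in the $T(h)$-local sphere.

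Let $\sigma$ be the Smith functor of an even space of dimension $(p+1)p^h$. The $E$-homology of $\Sph^B$ is free and even of rank $p^n$, which is smaller. So $\sigma(\Sph^B)=0$ by (F1). Then $\sigma(H)=0$, and therefore $R\otimes\sigma(Z)=0$.

On the other hand, the Morava $E$-homology of $Z$ at height $h$ is free and even of rank $(p+1)p^h$. So $\sigma(Z)$ is a nonzero dualizable $T(h)$-local spectrum. Its product with a type $h$ complex is compact and nonzero. By (F1), $R$ is annihilated by all compact $T(h)$-local spectra, and so $R=0$.
\end{proof}

Let $K=K(\ZZ/p,h)$. The Fourier transforms at heights $h$ and $n$, together with the assembly map, give a map of Hopf algebras
\begin{equation}\label{char}
\one^{\Fp}\simeq\one[K]\rightarrow\lambda(A[K])\simeq H.
\end{equation}
The same composite of assembly and Fourier transform is used in \cite[Section 4.3]{rag} to describe splitting algebras. It assigns to each point $g$ a locally constant $\Fp$-valued function $\chi(g)$, which is additive in $g$. Let $e_i$ be the idempotent on which $\chi=i$, and put $H_i=e_iH$. So $H=\prod_{i\in\Fp}H_i$.

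Since $B$ is connected, it acts on each $H_i$. For the same reason, an idempotent of $\one^B$ is determined by its value at the base point. So $e(g)=1$ implies $\chi(g)=0$.

\begin{lem}\label{tors}
There is an idempotent $\epsilon\in\pi_0\Theta\one$ such that $\epsilon e_i=e_i$ for $i\neq0$, and $\epsilon H^{hB}\simeq(\epsilon\one)^{\oplus p}$.
\end{lem}
\begin{proof}
Let $g$ and $x$ be the two tautological points over $H_1\otimes H_i$. Consider the factor of this algebra on which $e(x-ig)=0$, and the points
$$0,\ g,\ \dots,\ (p-1)g,\ x.$$
Every difference of two of them, other than $\pm(x-ig)$, has a nonzero constant value of $\chi$. So Lemma \ref{rank} applies, and the factor is zero.

Thus, when $\chi(g)=1$, the conditions $\chi(x)=i$ and $e(x-ig)=1$ are equivalent. The shear map $(g,x)\mapsto(g,x-ig)$ of $B\times B$ therefore gives an equivalence of $H_1$-algebras
$$H_1\otimes H_i\simeq H_1\otimes\one^B,$$
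which is equivariant for translation on the second factor. We have $(\one^B)^{hB}=\one$, and fixed points commute with tensor products by (F2). Hence the unit $\one\rightarrow H_i^{hB}$ becomes an equivalence after tensoring with $H_1$. Taking fixed points in the first factor, the same is true after tensoring with $J=H_1^{hB}$.

The case $i=1$ says that $J$ is an idempotent algebra. It is dualizable by (F2). If $J'$ is the fiber of $\one\rightarrow J$, then $J\otimes J'=0$, and so $J^\vee\otimes J'=0$ because $J^\vee$ is a $J$-module. Thus the boundary map $J\rightarrow\Sigma J'$ is null, and $J=\epsilon\one$ for an idempotent $\epsilon$.

We have shown that $\epsilon H_i^{hB}\simeq\epsilon\one$ for all $i$. Finally, $H_1$ is a $J$-algebra, and multiplication by $i$ identifies $H_i$ with $H_1$ for $i\neq0$. So $\epsilon e_i=e_i$.
\end{proof}

\begin{thm}\label{key}
Let $M\in\mathcal{C}$. If $\epsilon\Theta\lambda M=0$, then $\epsilon\Theta\lambda(M^B)=0$.
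\end{thm}
\begin{proof}
The spectrum $N=\epsilon\Theta\lambda(M^B)=\epsilon\Theta(\lambda M\otimes H)$ is $T(h)$-local, and $B$ acts on it. By Lemma \ref{tors}, $N^{hB}\simeq(\epsilon\Theta\lambda M)^{\oplus p}=0$. Since $h\geq2$, (F4) gives $N=0$.
\end{proof}

We also have to know that $\epsilon$ is visible in $E$-theory. The map $A\rightarrow\bar E$ induces a ring map from $\Theta\one$ to $E'=L_{T(h)}(A_h\wedge\bar E)$. Let $F=u_h^{-1}\bar E/I_h$. Its homotopy is a graded field, and the functor $F\otimes_{\bar E}-$ inverts $T(h)$-equivalences.

\begin{lem}\label{vis}
The image of $\epsilon$ in $\pi_0E'$ is nonzero.
\end{lem}
\begin{proof}
Consider the localization map $\iota:\bar E\wedge K\rightarrow L_{K(n)}(\bar E\wedge K)$, with the reduced and uncompleted smash product as its source. Suppose that $\epsilon$ maps to zero. Then the idempotents $e_i=\epsilon e_i$, for $i\neq0$, vanish in $L_{T(h)}(A_h\wedge L_{K(n)}(\bar E\wedge K_+))$. By (\ref{char}) they come from the idempotents which generate the augmentation ideal of $A_h[K]$. So $L_{T(h)}(A_h\wedge\iota)$ is null as a map of $\bar E$-modules. Since $F_*A_h\neq0$, the K\"unneth formula shows that $F\otimes_{\bar E}\iota$ is zero on homotopy groups.

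We will exhibit a class on which it is not zero. Modulo $I_h$ the $p$-series is divisible by $x^{p^h}$. By the Gysin sequence of $B\rightarrow\mathbb{C}P^\infty$, the class dual to $x^{p^i}$ lifts to a class $a_{(i)}$ in the uncompleted homology $(\bar E/I_h)_*B$, for $0\leq i<h$. The cup product map $B^{\wedge h}\rightarrow K$ gives a class
$$y=a_{(0)}\circ a_{(1)}\circ\dots\circ a_{(h-1)}\in\pi_*(\bar E/I_h\wedge K).$$
By Ravenel and Wilson \cite{rw}, $K(n)_*K$ is finite dimensional and even, and the image of $y$ in Morava $K$-theory is nonzero. (For $p=2$ see the appendix of \cite{jw}.) So $\pi_*L_{K(n)}(\bar E/I_h\wedge K)$ is free over $\bar{\mathbb{F}}_p[[u_h]]$, and the image of $y$ in it is nonzero. It remains nonzero when $u_h$ is inverted.
\end{proof}

\section{The nonexistence of exponents}\label{sm}

\begin{proof}[Proof of Theorem \ref{main}]
We keep the notation of the last section. Let $Y\in\mathcal{S}$ be $\Phi_nS^q$ or $\Phi_{K(n)}S^q$, and suppose that it has a $v_h$-exponent. By Corollary \ref{twist}, so does $A\wedge Y$. In particular $A\wedge Y$ is $T(h)$-acyclic, and $\Theta\lambda(A\wedge Y)=0$.

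Consider the dualizable objects $Z\in\mathcal{S}$ for which
$$\epsilon\Theta\lambda(A\wedge Y\wedge Z)=0.$$
They form a thick subcategory. By Theorem \ref{key} and induction, it contains $\Sph^{B^k}$ for all $k$. By Section \ref{bk}, it therefore contains the dual $DY$. So the ring spectrum $\epsilon\Theta\lambda(A\wedge Y\wedge DY)$ is zero.

Let $N$ be the perfect $\bar E$-module $L_{K(n)}(\bar E\wedge Y)$. The ring above maps to $\epsilon E'\otimes_{\bar E}\mathrm{End}_{\bar E}(N)$, so the latter is zero too. Hence $\epsilon E'\otimes_{\bar E}N=0$.

By Lemma \ref{vis}, $\epsilon E'$ is a nonzero $T(h)$-local $\bar E$-module. So $F\otimes_{\bar E}\epsilon E'$ is a nonzero sum of suspensions of $F$. It follows that $F\otimes_{\bar E}N=0$. By Nakayama's lemma, $\pi_*N$ vanishes at the prime ideal $I_h$. This contradicts Corollary \ref{supp}.
\end{proof}

\section{The intermediate heights at large primes}\label{sl}

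In this section we will prove Theorem \ref{large}. As $p$ is odd, (\ref{ehp}) splits. So we may take $Y=\Phi_{K(n)}S^{2m+1}$ with $m\geq1$. We suppose that $Y$ has a $v_h$-exponent.

Choose $V$ to be a generalized Moore spectrum, so that
$$R=E_0V=E_0/(p^{i_0},\dots,u_{h-1}^{i_{h-1}}).$$
After replacing $v$ by a power, $E\wedge v$ is multiplication by a power of $v_h$. Let $\Omega=R/(u_h^\infty,\dots,u_{n-1}^\infty)$, which is the injective hull of the residue field of $R$. Put
$$N_j=\mathrm{Tor}_j^{E_0}(M_m,\Omega)=H^{n-j}(C\otimes\Omega),\qquad0\leq j\leq n.$$
The Matlis dual of $N_0$ is $\Hom(M_m,R)$. It has no $u_h$-torsion, and it is nonzero by Corollary \ref{supp}. So there is a largest $j$ for which $N_j$ is not killed by a power of $u_h$. We write $N$ for this module.

\begin{lem}\label{upper}
There is a constant $b$ such that $u_h^{bp^k}$ annihilates $N^{U_k}$ for all $k\geq1$.
\end{lem}
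\begin{proof}
Let $X$ be the $n^{th}$ monochromatic layer of $Y\wedge V$. It is a colimit of spectra $Y\wedge V\wedge W$, where $W$ has $2^n$ cells. So a power of $v$ annihilates $\pi_*X$.

The central subgroup $\mu_{p-1}\subset S_n$ acts on $N_i\otimes\omega^t$ with weight $t-m$. Since $2(p-1)>n$, this forces the K\"unneth spectral sequence for $E_*X$ to collapse and to split. So, up to an overall shift, $E_*X$ is the sum of the modules $N_i\otimes\omega^t$, placed in degrees $2t+i$.

In the spectral sequence $H^s(G_n;E_*X)\Rightarrow\pi_*X$ we have $s\leq n^2$, and only $t\equiv m$ modulo $p-1$ contributes. Since $2(p-1)>n^2+n$, a differential $d_r$ on the cohomology of $N_j$ can only land in the cohomology of $N_{j+r-1}$. These targets are killed by a fixed power of $v$. So a fixed power of $v$ carries $H^0(G_n;N\otimes\omega^t)$ into the Hurewicz image. It follows that a fixed power $v^c$ kills $H^0(G_n;N\otimes\omega^t)$ for all $t$. By Galois descent, the same holds for $S_n$.

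Let $S\subset S_n$ be the pro-$p$ Sylow subgroup. The invariants $(N\otimes\omega^t)^S$ split into eigenspaces for $\mu_{p^n-1}$. An eigenvector is killed by some $\mm^a$. We can multiply it by a generator of some $\omega^{t'}$ which is $S$-invariant modulo $\mm^a$ and has the opposite weight: take $t'$ highly divisible by $p$, in the right class modulo $p^n-1$. The product is $S_n$-invariant. Hence $v^c$ kills $(N\otimes\omega^t)^S$ for all $t$.

Let $I$ be the augmentation ideal of $\ZZ[S]$. Since $v$ is equivariant, induction on $l$ shows that an element killed by $I^l$ is killed by $v^{cl}$. It remains to see that the augmentation ideal of $\ZZ/p^{i_0}[S/U_k]$ is nilpotent of order $O(p^k)$. Up to a constant factor, we may replace this ring by $\Fp[U_1/U_k]$. The group $U_1$ is uniform, so the associated graded ring is commutative \cite{laz}. It has $n^2$ generators, and their $p^k$-th powers vanish.
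\end{proof}

\begin{lem}\label{lower}
There is a $\delta>0$ such that, for large $k$ and $a\leq\delta p^{hk}$, the group $U_k$ acts trivially on $C\otimes\Omega[\mm^a]$.
\end{lem}
\begin{proof}
This is Drinfeld's rigidity argument. We have $[p](x)\in(I_hx,x^{p^h})$, and $I_h$ is nilpotent in $R$. So there is a constant $k_0$ such that $[p^{k+k_0}](x)$ is divisible by $x^{p^{hk}}$ over $R$. Lift $\xi\in\mathcal{O}_D$ to any power series over $R$ without constant term. Its composite with $[p^{k+k_0}]$ is then an endomorphism of the formal group over $R_k=R/\mm^{p^{hk}}$.

Hence each $g\in U_{k+k_0+n+i_0}$ lifts to an automorphism of $\GG$ over $R_k$ which is congruent to $1$ modulo $p^{n+i_0}$. Such an automorphism fixes all subgroups of order at most $p^n$, and it acts trivially on the Lie algebras of the quotients. So $g$ acts trivially on $R_k$ and on $C\otimes R_k$.

Finally, let $\mathfrak{q}=(u_h^a,\dots,u_{n-1}^a)$. When $a/p^{hk}$ is small enough we have $\mm^{p^{hk}}\subset\mathfrak{q}^2$ in $R$. Then $g$ changes the generators of $\mathfrak{q}$ by a matrix congruent to $1$ modulo $\mathfrak{q}$, so it fixes the class $1/(u_h^a\cdots u_{n-1}^a)\in\Omega$. The multiples of this class include $\Omega[\mm^a]$.
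\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $Q$ be the Matlis dual of $N$. It is a homology module of the complex $\Hom(C,R)$, and $Q[u_h^{-1}]\neq0$. Take $a=\lfloor\delta p^{hk}\rfloor$. By the two lemmas, $u_h^{bp^k}$ kills the image of $H^*(C\otimes\Omega[\mm^a])$ in $N$. Dually, it kills the image of $Q$ in the homology of $\Hom(C,R/\mm^a)$. By the Artin-Rees lemma there is a constant $a_0$ with
$$u_h^{bp^k}Q\subset\mm^{a-a_0}Q.$$
Choose a local homomorphism from $R$ to a discrete valuation ring, such that $u_h$ has nonzero image and $Q$ has positive rank after base change. Comparing valuations gives $a-a_0=O(p^k)$. This is impossible for $h\geq2$.
\end{proof}

\section{The $v_1$-exponent at height two}\label{sv}

In this section we will prove Theorem \ref{vone}. By (\ref{ehp}) it is enough to treat $Y=\Phi_{K(2)}S^{2m+1}$ with $m\geq1$. The method is the one used by Tate and Sen for Galois cohomology \cite{tate}, \cite{sen}: one shows that $g-1$ has a bounded inverse for a suitable group element $g$.

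Let $\KK=\mathbb{F}_{p^2}((u_1))$. We apply Lemma \ref{prod} to $\Lambda=\KK$. Now $T$ has order $p$, so the \v{C}ech factor is the module $N=\mathcal{O}(X_T)/\KK$, placed in degree one. The complex $C(\GG^0)$ has cohomology $\omega^{-m}$ in degree zero and $\omega^{-pm}$ in degree one. By Theorem \ref{ehom}, each group $E^\wedge_j(Y/p)$ is a twist of a cohomology group of $C/p$. So it is a finitely generated $\mathbb{F}_{p^2}[[u_1]]$-module, and equivariantly
\begin{equation}\label{gen}
E^\wedge_j(Y/p)[u_1^{-1}]\cong N\otimes\omega^t\quad\text{for some }t.
\end{equation}

The scheme $X_T$ is a torsor under a form of $\mu_p$. Let $\KK'$ be the splitting field of this form. Its degree over $\KK$ divides $p-1$, so the action of the pro-$p$ group $U_1$ lifts uniquely to $\KK'$. Let $\mathcal{O}'$ be its ring of integers, $w$ a uniformizer, and $\nu$ the valuation with $\nu(w)=1$.

Over $\KK'$ the torsor has an equation $y^p=f$, with $f\neq0$. The element $f$ is not a $p^{th}$ power. Otherwise $\GG[p]$ would have a nonzero point over an extension of $\KK$ of degree prime to $p$, whereas the nonzero roots of the $p$-series have $u_1$-adic valuation $1/(p^2-p)$. We get an equivariant decomposition into weights,
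$$N\otimes_\KK\KK'=\bigoplus_{i=1}^{p-1}\KK'y^i.$$

\begin{lem}\label{ts}
There are integers $k\geq2$ and $c$ with the following property. For every $0<i<p$, every $t\in\ZZ$ and every $\mathcal{O}'$-lattice $L$ in the line $\KK'y^i\otimes\omega^t$, the map
$$H^*(U_k;w^cL)\rightarrow H^*(U_k;L)$$
is zero.
\end{lem}
\begin{proof}
For $g\in U_1$, put $d(g)=\nu(gw/w-1)\geq1$. The operator $g-1$ raises valuations on $\KK'$ by at least $d(g)$. Let $d_k$ be the minimum of $d$ on $U_k$. It is finite: otherwise $U_k$ would act by automorphisms of $\GG_\KK$, but $U_k$ is not abelian, and the endomorphism ring of an ordinary group of height two is commutative. For $k\geq2$, every element of $U_{k+1}$ is a $p^{th}$ power from $U_k$. Since $g^p-1=(g-1)^p$, we get $d_{k+1}\geq pd_k$.

As $f$ is not a $p^{th}$ power, the number $\delta=\nu(wf^{-1}df/dw)\geq0$ is finite. Fix $k$ with $d_k>\delta$ and $p^{k-1}\geq10$. For $g\in U_k$, Taylor expansion gives $\nu(gf/f-1)=d(g)+\delta$. Hence $gy^i/y^i-1$ has valuation
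$$s(g)=(d(g)+\delta)/p,$$
which is less than $d(g)$ whenever $d(g)$ is finite. Also $g$ multiplies a generator of $\omega$ by an element of $1+w^{d(g)}\mathcal{O}'$, because $v_1$ is invariant. So $g-1$ raises all valuations on $\KK'y^i\otimes\omega^t$ by exactly $s(g)$, independently of $i$ and $t$.

Choose $g\in U_k$ with $d(g)=d_k$. Put $\gamma=g-1$, $c=5s(g)$ and $a=10d_k$, so that $a>2c$. Then $\gamma^5$ maps each $w^jL$ bijectively onto $w^{j+c}L$. Since $d_{2k}/p\geq a$, the subgroup $U_{2k}$ acts trivially on $L/w^aL$. The quotient $U_k/U_{2k}$ is abelian, so $\gamma$ is an equivariant endomorphism of $L/w^bL$ for all $b\leq a$.

Consider the spectral sequence
$$H^*\big(U_k/U_{2k};H^*(U_{2k};\Fp)\otimes L/w^bL\big)\Rightarrow H^*(U_k;L/w^bL).$$
By \cite{laz}, $H^*(U_{2k};\Fp)$ is the exterior algebra on the dual of $U_{2k}/U_{2k+1}$, and $U_k$ acts trivially on it. So $\gamma$ acts as zero on the $E_2$-term. As $U_k$ has cohomological dimension $4$, the operator $\gamma^5$ is zero on the abutment.

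The natural map $w^cL/w^aL\rightarrow L/w^{a-c}L$ is the composite of the equivariant isomorphism $\gamma^{-5}$ with the endomorphism $\gamma^5$ of the target. So it is zero on cohomology. Since $a-c>c$, the image of $H^*(U_k;w^cL)$ in $H^*(U_k;L)$ lies in the image of $H^*(U_k;w^{c+1}L)$.

Apply this conclusion to all the lattices $w^jL$. By induction, the image of $H^*(U_k;w^cL)$ maps to zero in every $H^*(U_k;L/w^jL)$. These groups are finite, so their inverse limit is $H^*(U_k;L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vone}]
Let $M$ be $E^\wedge_0(Y/p)$ or $E^\wedge_1(Y/p)$. It is an equivariant summand of $M\otimes\mathcal{O}'$. By (\ref{gen}), the latter maps to a sum of lattices as in Lemma \ref{ts}, with kernel and cokernel killed by a power of $u_1$. Multiplication by $v_1^c$ on the twists of such a lattice factors through the inclusion in the lemma. So a fixed power of $v_1$ kills $H^*(U_k;M\otimes\omega^t)$ for all $t$.

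The spectral sequence $H^s(U_k;E^\wedge_*(Y/p))\Rightarrow\pi_*(E^{hU_k}\wedge Y/p)$ of \cite{dh} has $s\leq4$. So $E^{hU_k}\wedge Y$ has a $v_1$-exponent.

Finally, $E$ is descendable over the $K(2)$-local sphere \cite{mat}, and hence so is the finite Galois extension $E^{hU_k}$. Thus $Y$ is a retract of a finite stage of its descent tower. The layers of this tower are retracts of finite sums of suspensions of $E^{hU_k}\wedge Y$. So $Y$ has a $v_1$-exponent.
\end{proof}

\section{Passage to the actual homotopy groups}\label{sa}

Since Theorem \ref{main} is telescopic, it produces actual unstable classes. Let $V$ have type $h\geq2$, let $n=h+1$, and let $W_a$ be a finite complex stably dual to $V\wedge V/v^a$, up to suspension. Then $\pi_*(\Phi_nS^q\wedge V\wedge V/v^a)$ is the periodic homotopy $v_n^{-1}\pi_*(S^q;W_a)$. By Lemma \ref{crit}, for every $c$ there are an $a$ and a map from a suspension of $W_a$ to $S^q$ whose composite with $v^c$ is $v_n$-periodic, and in particular essential. Both the sphere and the number of cells of $W_a$ stay fixed as $c$ grows.

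One can also phrase this in terms of the monochromatic groups, which are the homotopy groups of the fiber of
$$\Phi_nS^q\wedge V\rightarrow\Phi_nS^q\wedge v^{-1}V.$$
Every element of these groups is killed by some power of $v$. By Lemma \ref{crit} and Theorem \ref{main}, the powers needed are unbounded.

We have not proved that the $v$-power torsion of the unlocalized groups $\pi_*(S^q;V)$ is unbounded, since the classes above could be reductions of $v$-periodic classes. Nor does Theorem \ref{vone} settle Hovey's problem on the unlocalized $v_1$-torsion. We also leave open the existence of $v_1$-exponents for $\Phi_2S^q$, and for $\Phi_{K(n)}S^q$ with $n\geq3$. The same goes for the range $2\leq h\leq n-2$, telescopically or at small primes.

\end{document}
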